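# Constant-Round Classical Protocols in a Quantum World, from LWE Alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hallgren, Smith and Song showed that if learning with errors (LWE) is hard for quantum computers, then two classical parties can evaluate any function securely against a quantum attacker. Their protocol takes polynomially many rounds. The constant-round protocols found since then either relax the notion of simulation or add a circular-security assumption.

We show that neither concession is needed. Assuming only that LWE is hard for polynomial-size quantum circuits, we construct constant-round classical protocols for every polynomial-time function of two or more parties. The protocols need no setup and tolerate any number of malicious parties. The simulator runs in strict quantum polynomial time and has negligible error. Our main tool lets a quantum simulator obtain an arbitrarily long homomorphic evaluation key from a short classical conversation.

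## 1 Introduction

Secure function evaluation lets mutually distrustful parties compute on their joint inputs while revealing only the result. Security is proved by simulating the attacker, and classical simulators usually work by saving and restoring the attacker's state. This cannot be done when the attacker is quantum. Hallgren, Smith and Song [HSS15], and independently Lunemann and Nielsen [LN11], nevertheless obtained classical two-party protocols with quantum security from LWE. These protocols take polynomially many rounds, and [HSS15] asked whether even zero knowledge is possible in a constant number.

There is a real obstacle. Unless NP ⊆ BQP, constant-round zero knowledge for NP has no black-box quantum simulator [CCLY21]. Bitansky and Shmueli [BS20] went around this barrier by running the attacker's circuit under quantum homomorphic encryption. The attacker is chosen after the protocol, so the encryption must support circuits of unbounded polynomial depth. From LWE we only know *leveled* schemes, whose evaluation key grows with the depth. For this reason [BS20] and its successors also assume circular security, which is not known to follow from LWE. This leaves the question: *does LWE alone give constant-round protocols with the standard simulation guarantee?*

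### 1.1 Our Contributions

We answer this question affirmatively, for any number of parties (Theorem 4.12). In the table, *full* simulation means strict polynomial time and negligible error, as in [HSS15]. An *ε-simulator* has error ε and runs in time polynomial in 1/ε.

| Work | Task | Rounds | Simulation | Sufficient assumption |
|---|---|---|---|---|
| [HSS15, LN11] | two-party | polynomial | full | LWE |
| [CLPY25] | two-party | any ω(1) | full | semi-honest oblivious transfer |
| [CLPY25] | multi-party | polynomial | full | semi-honest oblivious transfer |
| [CCLY22, CLPY25] | two- and multi-party | constant | ε | LWE |
| [BS20] | zero knowledge | constant | full | LWE and circular security |
| [ABG+21, LPY23] | multi-party | constant | full | LWE and circular security |
| **This work** | **multi-party** | **constant** | **full** | **LWE** |

We use polynomial hardness of LWE with a subexponential modulus. The earlier constant-round protocols with full simulation also use such a modulus, for compute-and-compare obfuscation. The proof has three parts.

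**From ε-Simulation to Full Simulation.** We define a *lock*, a short classical conversation that leaves a quantum server with an encrypted password and an evaluation key of any polynomial length it chooses. A lock turns ε-simulatable protocols into fully simulatable ones at a constant factor in rounds. The simulator plays the server. Honest parties ignore the lock and remain classical.

**Long Keys from Short Messages.** The server expands short seeds into long strings in superposition and then erases the seeds. Some strings are destroyed to test the erasure. The remaining strings, together with one short message, determine the evaluation key. We prove negligible soundness error in a constant number of rounds. The proof works because the key stays safe as long as a single seed is hidden.

**Keeping the Assumption Polynomial.** A cheating server could ask for a key of superpolynomial length, which our reductions cannot handle. We therefore require a server asking for length $2^j$ to show that it can store a delivered string of each length $2,4,\dots,2^j$. Every efficient server fails this audit at some polynomial length, where the reductions do apply.

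**Implications.** As special cases we get constant-round zero-knowledge arguments of knowledge for NP and constant-round string coin flipping, both with full quantum simulation. To our knowledge, neither was known from LWE alone.

### 1.2 Related Work

**Non-Black-Box Simulation.** The idea of running the attacker homomorphically and unlocking the result with an obfuscated program comes from [BS20] and Ananth and La Placa [AL20], following [BKP19]. We also take from [BS20] the idea of guessing whether the attacker aborts and correcting the guess by Watrous's rewinding [Wat09].

Alagic et al. [ABDS21] observed that leveled evaluation keys can be generated block by block, and used this to remove circular security from an impossibility result for obfuscation. Their extractor queries a program once per block. Ours cannot do that, because the attacker may abort with probability close to one.

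Superpolynomial length claims also arise in Barak's protocol [Bar01], where universal arguments deal with them [BG02]. Lombardi, Ma and Spooner [LMS22] avoid the black-box barrier differently, by changing the notion of simulator running time.

**Quantum Compression of Classical Messages.** Classically, maliciously secure delivery of a long output needs long communication [HW15]. Zhang [Zha23] showed that a quantum receiver escapes this bound, and the erase-and-test step in our protocol is his. His protocol reaches error ε with communication polynomial in 1/ε, using sequential repetition. The method has since been developed for succinct arguments for QMA [BLM26, BM26].

We need constant rounds, negligible error and a length chosen by the adversary. We obtain these for a game-based guarantee, which is weaker than Zhang's simulation-based one.

**Other Techniques.** Our claw states and their lossy-mode analysis adapt [BCM+18]. Comparing two independent challenges follows the parallel repetition proofs of [ACGH20, CCY20]. The succinct check follows [BKL+22]. Lemma 4.5 is a version of the shift-hiding functions of Peikert and Shiehian [PS18], built with the technique of [BTVW17]. The audit uses the entropy argument behind Nayak's bound [Nay99].

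### 1.3 Future Directions

Our number of rounds is a large constant, and the optimal number is open. It is also open whether LWE with polynomial modulus, or oblivious transfer alone, suffices. We do not treat adaptive corruption or concurrent execution.

**Organization.** Section 2 states the tools we cite, and Section 3 gives the security model. Section 4.1 derives full simulation from a lock, and Section 4.2 constructs the lock. Two lattice lemmas are proved in the appendices.

## 2 Preliminaries

The security parameter is $n$, and all statements are for sufficiently large $n$. An *efficient* adversary is a family of polynomial-size quantum circuits with quantum advice. Indistinguishability always refers to such adversaries. For bit strings, $u\cdot v$ is the inner product modulo 2.

**Assumption 1 (LWE).** There is a constant $\gamma>0$ such that, for every modulus $q(\nu)\le 2^{\nu^\gamma}$ and every polynomial $m(\nu)$, the pair $(\mathbf B,\mathbf Bs+e)$ is indistinguishable from uniform. Here $\mathbf B\in\mathbb Z_q^{m\times\nu}$ and $s\in\mathbb Z_q^\nu$ are uniform, and the entries of $e$ are discrete Gaussians of parameter $2\sqrt\nu$, truncated to $[-\nu,\nu]$.

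**Cryptographic Tools.** Assumption 1 gives pseudorandom functions (PRFs) and the tools below.

**Fact 2.1 (Leveled homomorphic encryption [GSW13]).** For every polynomial depth bound there is a semantically secure public-key scheme with deterministic, perfectly correct evaluation of Boolean circuits of that depth. Keys and evaluated bit ciphertexts have length independent of the circuit's size.

**Fact 2.2 (Leveled quantum homomorphic encryption [Mah18, Section 6]).** There is a semantically secure classical public-key scheme $(\mathsf{Gen},\mathsf{Enc},\mathsf{Dec})$ with the following property. Given key pairs $(pk_\ell,sk_\ell)$ for $0\le\ell\le T$, a *key chain of length $T$* consists of the blocks
$$pk_0\qquad\text{and}\qquad\big(pk_\ell,\ \mathsf{Enc}_{pk_\ell}(sk_{\ell-1})\big),\quad 1\le\ell\le T.$$
A quantum polynomial-time evaluator takes a key chain, a ciphertext $\mathsf{Enc}_{pk_0}(t)$, a unitary circuit $C$ with at most $T$ gates, and a state $\rho$. It outputs a Pauli-padded state and an encryption under $pk_T$ of each pad bit, of length independent of $T$. For polynomial $T$, decrypting and removing the pad gives $C(|t\rangle\langle t|\otimes\rho)C^\dagger$, with negligible error in diamond norm.

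Here $pk_\ell$ includes the evaluation key of its level and $sk_\ell$ includes its trapdoor. With truncated noise and the trapdoors of Fact 2.4, correctness holds for every choice of key-generation and encryption coins.

**Fact 2.3 (Compute-and-compare obfuscation [GKW17, WZ17, GKVW20]).** Consider the program that outputs a message $z$ on inputs $x$ with $f(x)=s$, and outputs $\bot$ otherwise. It can be obfuscated with perfect correctness. If $s\in\{0,1\}^n$ is uniform and independent of $f$, $z$ and all side information, then the obfuscation is indistinguishable from one simulated from the sizes of $f$ and $z$.

**Fact 2.4 (Lattice trapdoors [MP12]).** For $q$ a power of two and a suitable $m=O(n'\log q)$, one can sample $\mathbf M\in\mathbb Z_q^{m\times n'}$, negligibly close to uniform, together with a trapdoor. The trapdoor recovers $x$ from $\mathbf Mx+e$ whenever $\|e\|_\infty\le q/(8m)$.

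**Fact 2.5 (State-preserving succinct arguments [LMS22], as formulated in [BKL+22]).** There is a four-message classical argument for relations decidable in time $\tau$. On instance $x$, its prover runs in time $\mathrm{poly}(n,|x|,\tau)$ and its verifier in time $\mathrm{poly}(n,|x|,\log\tau)$. For polynomial $\tau$ and $1/\varepsilon$ and any efficient prover, an efficient extractor outputs a transcript, a residual prover state and a witness such that:

1. The transcript and residual state are $\varepsilon$-indistinguishable from real ones, jointly with any side information.
2. The probability of an accepting transcript with an invalid witness is at most $\varepsilon+\mathrm{negl}(n)$.

**Implementable Operators.** Call an operator $M$ *implementable* if $M=(\mathbb 1\otimes\langle0|)U(\mathbb 1\otimes|0\rangle)$ for an efficiently constructible unitary circuit $U$. Given $\psi$, one can then produce $M\psi$ with heralded success probability $\|M\psi\|^2$. The Hadamard test also gives a $\pm1$ variable with mean $\mathrm{Re}\langle\psi|M|\psi\rangle$. Products of implementable operators are implementable.

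Suppose an efficient procedure maps a state to a value in $\{0,1,-1\}$. The Hermitian operator describing its expected value is implementable. To implement it, run the procedure coherently, apply the sign, flip a fresh ancilla if the value is $0$, and run the procedure backwards. In particular, the acceptance operator of an efficient test is implementable.

## 3 The Security Model

We use the stand-alone model of [HSS15], for a fixed number $N\ge2$ of parties. Communication is classical, synchronous and authenticated, with a broadcast channel if $N>2$. The adversary is malicious and rushing, and statically corrupts any set of parties.

Let $f$ be a classical, possibly randomized, polynomial-time function with $N$ inputs and $N$ outputs. The ideal functionality $\mathcal F_f$ collects the inputs, evaluates $f$, and gives the adversary the outputs of the corrupted parties. The adversary then decides whether the honest parties all receive their outputs or all abort.

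An execution of a protocol $\Pi$ with an adversary $\mathcal A$ defines a channel $M_{\Pi,\mathcal A}$. It maps the honest inputs and the adversary's input state to the honest outputs and the adversary's output state.

**Definition 3.1.** $\Pi$ *realizes* $\mathcal F_f$ if for every quantum polynomial-time $\mathcal A$ there is a quantum polynomial-time $\mathcal S$ such that $M_{\Pi,\mathcal A}$ and $M_{\mathcal F_f,\mathcal S}$ have indistinguishable outputs on every family of input states. The input may be entangled with a reference system held by the distinguisher.

$\Pi$ *ε-realizes* $\mathcal F_f$ if for every $\mathcal A$ and every inverse polynomial $\varepsilon$ there is a polynomial-time $\mathcal S_\varepsilon$ for which the distinguishing advantage is at most $\varepsilon+\mathrm{negl}(n)$. The protocol does not depend on $\varepsilon$.

**Fact 3.2 ([CCLY22] for $N=2$, [CLPY25] in general).** Under Assumption 1, every $\mathcal F_f$ is ε-realized by a constant-round classical protocol without setup.

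These simulators use the adversary as a black box, so a reference system can be carried in a private register that the adversary never touches. One extra broadcast round makes aborts unanimous.

**Trusted Parties with Memory.** A classical trusted party that works in several phases can be replaced by one function call per phase. Each call encodes the trusted party's state with an algebraic manipulation detection code [CDF+08] and gives the parties XOR shares of the encoding. The next call reconstructs the state, and tells everyone to abort if decoding fails.

Such a code detects, with overwhelming probability, any nonzero offset chosen independently of the encoding coins. If some party is honest, the corrupted shares are uniform and independent of the encoding. Hence, up to negligible error, the sequence of ideal calls is an execution with the stateful trusted party in which the adversary may abort at any phase.

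## 4 Constant-Round Classical Protocols with Quantum Security

**Theorem (Informal).** *Under LWE, every classical function has a constant-round classical protocol that is fully simulatable against quantum adversaries.*

The proof passes through one new object. Let $O[sk,s]$ be the program that, on input $(v,\hat c)$, outputs $sk$ if $v\oplus\mathsf{Dec}_{sk}(\hat c)=s$ and outputs $\bot$ otherwise.

**Definition 4.1 (Lock).** A *lock* is a constant-round protocol with classical messages between a server and a classical client that runs in fixed polynomial time. The client either rejects, or accepts holding a *password* $t\in\{0,1\}^n$ and a *response* $s\in\{0,1\}^n$. We require two properties.

- *Completeness.* There is a quantum server that takes $T=2^j$, for $1\le j\le n$, and runs in time $\mathrm{poly}(n,T)$. For polynomial $T$, with overwhelming probability the client accepts with $s\ne0^n$, and the server outputs a key chain of length $T$, a ciphertext $ct=\mathsf{Enc}_{pk_0}(t)$, and a program $\tilde O$ equivalent to $O[sk_T,s]$.
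- *Secrecy.* Every efficient server has negligible probability of making the client accept and then outputting $t$.

### 4.1 Basing Full Simulation on a Lock

**Theorem 4.2.** *Suppose Assumption 1 holds and a lock exists. Then every $\mathcal F_f$ is realized by a constant-round classical protocol without setup.*

We use a trusted party that hands control to anyone who knows a password.

> **Trusted party $\mathcal T_f$**
>
> 1. *Lock phases.* For each $i$, run an independent lock client with party $i$ as its server, one private exchange per phase. A malformed message makes that client reject but does not stop the execution.
> 2. *Input phase.* Party $i$ submits $(x_i,t_i')$. The first $i$ whose client accepted with password $t_i=t'_i$, if there is one, becomes the *master*. The master receives $s_i$ and $(x_1,\dots,x_N)$. All other parties receive zeros.
> 3. *Output phase.* If there is a master, it submits $(y_1,\dots,y_N)$. Otherwise set $(y_1,\dots,y_N)=f(x_1,\dots,x_N)$. Party $i$ receives $y_i$.

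> **Protocol $\Pi_f$**
>
> Turn $\mathcal T_f$ into one function call per phase, as in Section 3. Evaluate the calls in sequence using Fact 3.2. An honest party $i$ submits $\bot$ in the lock phases and $(x_i,0^n)$ in the input phase, and outputs $y_i$.

The protocol is classical and has constantly many rounds. The simulator will make an honest party the master. It holds that party's password only in encrypted form, so it runs the input phase under encryption. If the phase completes, the encrypted response makes $\tilde O$ release the decryption key.

#### 4.1.1 Proof of Theorem 4.2

Fix $\mathcal A$. If every party is corrupted there is nothing to prove, so fix an honest party $h$.

Let $C$ be the purified circuit that runs the input-phase subprotocol between $\mathcal A$ and the honest parties. It acts on their joint state and on a string $t'$. Party $h$ submits $(0,t')$, and the other honest parties submit $(0,0^n)$. The circuit writes the response received by $h$ into a register $\mathsf O$, or writes $0^n$ if $h$ has aborted.

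Let $T\ge2$ be the least power of two that bounds the size of $C$. The circuit $C$ does not contain the lock server, so this definition is not circular.

> **Trial $Q$**
>
> 1. Run the lock phases with $\mathcal A$. The honest parties follow $\Pi_f$, except that $h$ submits the messages of the lock server with parameter $T$.
> 2. Guess *stop* with probability 1/4, guess *go* with probability 1/4, and otherwise fail.
> 3. On *stop*, run $C$ in the clear with $t'=0^n$. Succeed if $h$ has aborted, in this phase or earlier.
> 4. On *go*, fail if $h$ has aborted or the server has no output. Otherwise evaluate $C$ homomorphically on $ct$ and measure $\mathsf O$, obtaining $v$. Let $\hat c$ be the encryption of the bit-flip pad on $\mathsf O$. Succeed if $\tilde O(v,\hat c)$ returns a key, and use that key to remove all pads.

> **Continuation after a successful trial**
>
> - After *stop*, send default inputs to $\mathcal F_f$, make it abort, and let $\mathcal A$ finish.
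> - After *go*, party $h$ holds the corrupted inputs. Send them to $\mathcal F_f$. Run the output phase with $h$ submitting the returned outputs for the corrupted parties and zeros for the others. Tell $\mathcal F_f$ to deliver exactly when $h$ does not abort.
>
> In both cases, output what $\mathcal A$ outputs.

Fix a family of input states. Let $\rho_{\rm real}$ be the output of the real execution, including the reference system. Define the experiments Stop and Go by running one trial with the corresponding guess forced, followed by the continuation. Let $\rho_{\rm stop}$ and $\rho_{\rm go}$ be their subnormalized outputs on success.

**Lemma 4.3.** *For the acceptance operator $Z$ of any efficient distinguisher, $\mathrm{tr}\,Z(\rho_{\rm stop}+\rho_{\rm go}-\rho_{\rm real})$ is negligible.*

*Proof.* Fix an inverse polynomial $\varepsilon$. Split $\mathcal A$ into one segment per subprotocol, and fix an $\varepsilon$-simulator for each segment.

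Suppose a subprotocol is run in the clear. Replacing it by the ideal call and its simulator changes any acceptance probability by at most $\varepsilon+\mathrm{negl}(n)$. Indeed, the earlier part of the experiment prepares an input state, and the later part is an efficient distinguisher. We make three changes.

1. In all three experiments, replace the lock-phase subprotocols in this way. The server of $h$ now talks to an honest client. By completeness, unless there is an abort, its key chain, ciphertext and program are well formed with overwhelming probability. The experiment also knows $t_h$ and $s_h$.
2. In Go, run $C$ in the clear with $t'=t_h$, and declare success if $\mathsf O$ contains $s_h$. By Fact 2.2 and the definition of $O[sk_T,s_h]$, this change is negligible.
3. In all three experiments, replace the remaining two subprotocols, which are now run in the clear.

The total change is $O(\varepsilon)+\mathrm{negl}(n)$. Up to negligible error, the three experiments are now executions with $\mathcal T_f$ against the same efficient adversary.

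By secrecy, a corrupted party submits the password of an accepting client with only negligible probability. (The reduction simulates the other clients.) We exclude this event.

Up to the end of the input phase, the adversary then sees only its own clients' messages, independent uniform shares, and zeros. So its state, the reference system, its submitted inputs and its abort decisions have the same joint state in all three experiments.

Stop succeeds exactly when there is an abort by this point, and it then reproduces that branch of the real execution. If there is no abort, then in Go party $h$ is the master and receives $s_h\neq0^n$. So Go succeeds exactly on the complementary branch.

On that branch, in both Go and the real execution, $f$ is evaluated on the true honest inputs and the submitted corrupted inputs. The adversary is offered the corrupted outputs, and the honest parties receive theirs unless it aborts. These branches therefore agree as well.

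The quantity in the lemma is thus at most $O(\varepsilon)+\mathrm{negl}(n)$ in absolute value. It does not depend on $\varepsilon$, so it is negligible. ∎

It remains to remove the failed trials. Taking $Z=\mathbb 1$ shows that $Q$ succeeds with probability $1/4\pm\mathrm{negl}(n)$. This bound is uniform over input states, because the lemma applies to the worst family.

Purify $Q$. Let $P_0$ project onto zeroed ancillas, let $P$ project onto success, and put $M=PQP_0$. Then $\|M^\dagger M-P_0/4\|$ is negligible. Following [Wat09], the simulator $\mathcal S$ applies
$$Q'=-Q(\mathbb 1-2P_0)Q^\dagger(\mathbb 1-2P)Q$$
and then runs the continuation. This is allowed because $Q$ never contacts $\mathcal F_f$. Expanding the product gives
$$PQ'P_0=3M-4MM^\dagger M.$$
This operator is negligibly close to $2M$, which preserves the norm of valid inputs up to negligible error. The ideal execution with $\mathcal S$ therefore outputs a state negligibly close to
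$$4\cdot\tfrac14(\rho_{\rm stop}+\rho_{\rm go}).$$
By Lemma 4.3, this is indistinguishable from $\rho_{\rm real}$. The simulator uses $Q$ or its inverse three times, so it runs in strict polynomial time. ∎

### 4.2 Realizing a Lock from LWE

**Theorem 4.4.** *Under Assumption 1, a lock exists.*

#### 4.2.1 Two Building Blocks

A string $K\in\{0,1\}^n$ defines a key chain in which the coins of level $\ell$ are $\mathsf{PRF}_K(\ell)$. Let $F(K,\ell)\in\{0,1\}^w$ be block $\ell$ of this chain, for $0\le\ell\le2^n$. The function $F$ is computable in fixed polynomial time.

The first building block is a short encoding of the whole chain, masked by a linear function of a short key.

**Lemma 4.5 (Shift encoding).** *There are $\nu=\mathrm{poly}(n)$, a power of two $B=2^{\mathrm{poly}(n)}$, a modulus $q=2^{2n}B$, and polynomial-time algorithms as follows. A uniform string $pp$ determines efficiently computable matrices $\mathbf A_\ell\in\mathbb Z_q^{w\times\nu}$. The algorithm $\mathsf{Encode}(pp,K)$ outputs $k\in\mathbb Z_q^\nu$ and a string $E$ such that:*

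*(a) For every $\ell$, we have $\mathsf{Expand}(pp,E,\ell)=\mathbf A_\ell k+\frac q2F(K,\ell)+e_\ell$ with $\|e_\ell\|_\infty\le B$.*

*(b) For every $K$, the pair $(pp,E)$ is indistinguishable from uniform.*

The proof is in Appendix A.

A *seed* is a pair $\sigma=(k_\sigma,\kappa_\sigma)\in\mathbb Z_q^\nu\times\{0,1\}^n$, which we view as a string of $\lambda=\nu\log q+n$ bits. Its *expansion* at length $T$ is $G(\sigma)=(G_0(\sigma),\dots,G_T(\sigma))$, where
$$G_\ell(\sigma)=\mathbf A_\ell k_\sigma+\mathsf{PRF}_{\kappa_\sigma}(\ell)\in\mathbb Z_q^w.$$
This PRF takes values in $\{0,\dots,2^nB-1\}^w$. Note that $G$ does not depend on $K$. This will let us run the end of the protocol twice with independent secrets.

The second building block lets the server hold two seeds in superposition.

**Lemma 4.6 (Claws).** *For every polynomial $\mu$ there are a classical generator of keys with secrets, a public efficient test of whether $(b,x)$ is a* valid opening *of a string $y$ under a key, and an efficient family of hash functions $H$ with $\mu$-bit output, such that:*

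*(a) From the secret and any $y$ one can compute $(x_0,x_1)$ such that every valid opening $(b,x)$ of $y$ has $x=x_b$.*

*(b) Given the key, a quantum polynomial-time algorithm outputs $y$ and a state. With overwhelming probability the state is $(|0,x_0\rangle+|1,x_1\rangle)/\sqrt2$ and both openings are valid.*

*(c) Consider an efficient adversary that receives a key and either quits or sends $y$ with a valid opening $(b,x)$. It then receives a random $H$, sends a string $d$, and receives $d\cdot(x_0\oplus x_1)$ and a string $\xi$. It cannot distinguish $\xi=H(x_{1-b})$ from a uniform $\xi$.*

The proof is in Appendix B. We take $\mu=\lambda+1$, so each value of $H$ is a seed followed by one bit.

#### 4.2.2 The Delivery Protocol

The protocol gives the server the expansions of several seeds and ends with a *closing game*. In a closing game, a classical referee holds $pp$, $T$ and a multiset $\Omega$ of at most $n$ seeds. It sends one question, receives one answer, and accepts or rejects. It runs in time $\mathrm{poly}(n)$.

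**Definition 4.7.** A closing game is *$(S,\delta)$-hard at length $T$* if every efficient adversary wins the following experiment with probability at most $\delta+\mathrm{negl}(n)$.

1. The adversary receives $pp$ and $G(\sigma^*)$ for a uniform seed $\sigma^*$.
2. It outputs at most $n-1$ further seeds and an $S$-qubit state.
3. The referee is run on these seeds together with $\sigma^*$. The adversary must answer using only the question and the $S$-qubit state.

> **Protocol $\mathsf{Del}(T,\Gamma)$**, for $T\le 2^n$ and a closing game $\Gamma$
>
> 1. The client sends $pp$ and $n$ independent claw keys. For each $g\in[n]$ the server prepares a claw state and sends $y_g$. The client computes $x_{g,0}$ and $x_{g,1}$.
> 2. The client sends $c=(I,H)$, with $I\subseteq[n]$ uniform and $H$ random. Write
> $$(\sigma_{g,b},\theta_{g,b})=H(x_{g,b}),\qquad Y_{g,b}=(b,G(\sigma_{g,b})).$$
> For $g\in I$ the server measures its claw state and sends the opening. The client rejects if any opening is invalid. For $g\notin I$ the server computes $\sum_b(-1)^{\theta_{g,b}}|x_{g,b}\rangle|Y_{g,b}\rangle$, measures the first register in the Hadamard basis, and sends the outcome $d_g$. Define
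> $$\eta_g=\theta_{g,0}\oplus\theta_{g,1}\oplus d_g\cdot(x_{g,0}\oplus x_{g,1}).$$
> 3. The client sends a uniform $J\subseteq[n]$. An index $g\notin I$ is *tested* if $g\in J$ and *kept* otherwise. For kept $g$ the server measures in the standard basis, obtains $Y_{g,b_g}$, and sends $b_g$. For tested $g$ it measures in the Hadamard basis and obtains a long string $D_g$, which should satisfy
> $$D_g\cdot(Y_{g,0}\oplus Y_{g,1})=\eta_g.\tag{1}$$
> 4. The client sends a fresh public key for the scheme of Fact 2.1 and encryptions of both seeds of each tested index. The server homomorphically evaluates the left sides of (1) and returns the result. Using Fact 2.5, it proves knowledge of strings $D_g$ that produce this evaluated ciphertext. The client rejects unless the argument is accepted and the ciphertext decrypts to the bits $\eta_g$.
> 5. The client referees $\Gamma$ on $\Omega=\{\sigma_{g,b_g}:g\text{ kept}\}$ and outputs the verdict.

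After step 2 the honest server holds $|Y_{g,0}\rangle+(-1)^{\eta_g}|Y_{g,1}\rangle$ up to a scalar, so (1) holds.

In step 4 the matrices $\mathbf A_\ell$ are public and each $G_\ell$ has a circuit of fixed polynomial size. The parities add depth $O(n)$. One depth bound therefore serves all $T\le2^n$, and the client runs in fixed polynomial time.

**Theorem 4.8.** *Let $T$ and $S$ be polynomially bounded, and let $\Gamma$ be $(S,\delta)$-hard at length $T$. An efficient server that holds at most $S$ qubits when step 5 begins is accepted in $\mathsf{Del}(T,\Gamma)$ with probability at most $2\delta^{1/16}+\mathrm{negl}(n)$.*

Here is the idea. A server that can open an index knows at most one of its two seeds, and it can win the closing game only by naming that seed. Winning thus acts as a measurement of the bit $b$. Such a measurement destroys the coherence needed to satisfy (1). To make this precise, we run each challenge twice on the same state and find one index that is opened, tested and kept in different runs.

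#### 4.2.3 Proof of Theorem 4.8

**Removing the Succinct Check.** In the *long variant* of the protocol, the server sends the strings $D_g$ in step 3, the client checks (1) directly, and step 4 is omitted.

Take a server for the original protocol and an inverse polynomial $\varepsilon$. Replace the argument in step 4 by the extractor of Fact 2.5, and require the extracted strings to form a valid witness. This lowers the acceptance probability by at most $2\varepsilon+\mathrm{negl}(n)$.

For a valid witness, the decryption check is equivalent to (1). We may therefore check only (1) for the extracted strings, which does not lower the acceptance probability. The decryption key is now unused, so we can replace the encrypted seeds by encrypted zeros at negligible cost.

The server can now generate this ciphertext and run the extractor by itself. This gives an efficient server for the long variant with the same behavior in step 5. Since $\varepsilon$ is arbitrary, it suffices to prove the bound for the long variant.

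**Notation.** Fix a server for the long variant with acceptance probability $p$, and purify its actions in steps 1–3. After step 1 it holds a unit vector $\psi$, which depends on the classical data generated so far. On challenge $c$ it applies a unitary $U_c$ and measures its reply $\alpha$. Put $L_\alpha=|\alpha\rangle\langle\alpha|U_c$. Sums over $\alpha$ range over replies whose openings are all valid.

Let $V_J$ be the acceptance operator of the rest of the protocol on second challenge $J$. It depends on $c$, $\alpha$ and the client's secrets. The referee's coins are averaged inside it. Then
$$p=\mathbb E\,\langle\psi|W_c|\psi\rangle,\qquad W_c=\sum_\alpha L_\alpha^\dagger\,(\mathbb E_JV_J)\,L_\alpha .$$
We have $0\le V_J,W_c\le\mathbb 1$. Openings are publicly checkable, so $W_c$ is implementable without the secrets of the indices in $I$.

**Running the First Challenge Twice.** Let $c'=(I',H')$ be an independent challenge. Put $\phi=W_{c'}\psi$ and $\chi_\alpha=L_\alpha\phi$. By Cauchy–Schwarz,
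$$p^2\le\mathbb E\,\|\mathbb E_cW_c\psi\|^2=\mathbb E\,\langle\psi|W_cW_{c'}|\psi\rangle\le\mathbb E\,\|W_c\phi\|.$$
Since $W_c^2\le W_c$, it follows that
$$p^4\le\mathbb E\,\langle\phi|W_c|\phi\rangle=\mathbb E\sum_\alpha\langle\chi_\alpha|V_J|\chi_\alpha\rangle .$$

**Running the Second Challenge Twice.** Let $J'$ be an independent copy of $J$. Because $\sum_\alpha\|\chi_\alpha\|^2\le1$, Cauchy–Schwarz gives
$$p^8\le\mathbb E\sum_\alpha\|\mathbb E_JV_J\chi_\alpha\|^2=\mathbb E\sum_\alpha\langle\chi_\alpha|V_JV_{J'}|\chi_\alpha\rangle .$$

For $a\in\{0,1\}^n$, consider the following procedure. Send $J'$, measure the reply, and play the closing game without checking (1). Output $0$ if the referee rejects. Otherwise output
$$(-1)^{\sum_{i\in J'\setminus I}a_i\,D_i\cdot(Y_{i,0}\oplus Y_{i,1})}.$$
Let $R_a$ be the operator describing the expected output, so that $\|R_a\|\le1$. Let
$$\omega_a=(-1)^{\sum_{i\in J'\setminus I}a_i\eta_i}.$$
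Averaged over uniform $a$, the product of these two signs is $1$ if every equation (1) holds and $0$ otherwise. Hence $V_{J'}=\mathbb E_a\,\omega_aR_a$, and
$$p^8\le\mathbb E\sum_\alpha\omega_a\,\mathrm{Re}\,\langle\chi_\alpha|V_JR_a|\chi_\alpha\rangle .\tag{2}$$

**Choosing an Index.** Let $g$ be the least index with $g\in I'\setminus I$, $g\in J'\setminus J$ and $a_g=1$. It exists except with probability $(31/32)^n$. We discard the other outcomes, which changes (2) by a negligible amount.

For $\beta\in\{0,1\}$ let $\Pi_\beta=U_{c'}^\dagger P_\beta U_{c'}$, where $P_\beta$ projects onto the valid replies to $c'$ that open $g$ with bit $\beta$. By the formula for $W_{c'}$, the vector $\phi$ lies in the range of $\Pi_0+\Pi_1$. So
$$\chi_\alpha=\chi^0_\alpha+\chi^1_\alpha,\qquad\text{where }\chi_\alpha^\beta=L_\alpha\Pi_\beta\phi\text{ and }\sum_\alpha\|\chi^\beta_\alpha\|^2\le1 .$$
This splits (2) into two diagonal terms and two cross terms. We bound all four using one adversary for Lemma 4.6(c).

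> **Reduction $\mathcal B_\beta$**
>
> 1. Sample $I,c',J,J',a$, which determine $g$. Place the challenge key at position $g$. Generate $pp$ and the other keys, and run step 1 of the protocol.
> 2. Apply $W_{c'}$. This needs no secret for $g$, because $g\in I'$.
> 3. Apply $U_{c'}$, project with $P_\beta$, read the opening of $g$, and apply $U_{c'}^\dagger$.
> 4. Send $y_g$ and this opening to the challenger, and receive $H$. Run the server on $c=(I,H)$ and measure $\alpha$.
> 5. Send $d_g$. Receive $d_g\cdot(x_{g,0}\oplus x_{g,1})$ and $\xi$, and use $\xi$ as $(\sigma_{g,1-\beta},\theta_{g,1-\beta})$.
>
> Quit with value $0$ if $g$ does not exist, if applying an operator fails, or if $\alpha$ is invalid.

By Lemma 4.6(a), the opening read in step 3 can only be $(\beta,x_{g,\beta})$, so reading it causes no disturbance. When $\xi$ is real, $\mathcal B_\beta$ therefore ends with the subnormalized vector $\chi_\alpha^\beta$. It also knows $\omega_a$ and all the data needed to implement $V_J$ and $R_a$.

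**The Diagonal Terms.** Extend $\mathcal B_\beta$ by a Hadamard test for $V_JR_a$, and multiply the outcome by $\omega_a$. With real $\xi$, the mean of the result is
$$\mathbb E\sum_\alpha\omega_a\,\mathrm{Re}\,\langle\chi^\beta_\alpha|V_JR_a|\chi^\beta_\alpha\rangle .$$

The bit $\theta_{g,1-\beta}$ is not used in $R_a$. It is not used in $V_J$ either, since $g$ is kept under $J$. But flipping it flips $\omega_a$, because $a_g=1$ and $g\in J'\setminus I$.

With uniform $\xi$ the mean is therefore exactly zero. By Lemma 4.6(c), each diagonal term is negligible.

**The Cross Terms.** Write $V_J=V_J^0+V_J^1$, where $V_J^b$ accepts only if the server also announces $b_g=b$.

**Claim 4.9.** *For $\beta\in\{0,1\}$ and $R\in\{\mathbb 1,R_a\}$,*
$$\mathbb E\sum_\alpha\|V_J^{1-\beta}R\,\chi_\alpha^\beta\|^2\le\delta+\mathrm{negl}(n).$$

*Proof.* Extend $\mathcal B_\beta$ as follows. Apply $R$, send $J$, measure the reply, and play the closing game. Succeed if $R$ was applied successfully, $b_g=1-\beta$, and the referee accepts. Since $(V_J^{1-\beta})^2\le V_J^{1-\beta}$, the success probability with real $\xi$ is at least the left side of the claim.

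By Lemma 4.6(c), we may make $\xi$ uniform at negligible cost. Then $\sigma^*=\sigma_{g,1-\beta}$ is a uniform seed, and it is used in only two places.

- It enters $R_a$ through $Y_{g,1-\beta}=(1-\beta,G(\sigma^*))$. The referee inside $R_a$ does not use it, because $g$ is tested under $J'$.
- It is one of the seeds of the final referee, whose coins are fresh.

Everything before the final closing game can thus be carried out from $pp$ and $G(\sigma^*)$. The final answer is computed from an $S$-qubit register. This is an adversary as in Definition 4.7. ∎

For each $\beta$, expanding $V_J$ gives
$$|\langle\chi^{1-\beta}_\alpha|V_JR_a|\chi^\beta_\alpha\rangle|\le\|V_J^\beta\chi_\alpha^{1-\beta}\|\,\|\chi_\alpha^\beta\|+\|\chi_\alpha^{1-\beta}\|\,\|V_J^{1-\beta}R_a\chi_\alpha^\beta\| .$$
Sum over $\alpha$, take expectations, and apply Cauchy–Schwarz and Claim 4.9. Each cross term is then at most $2\sqrt\delta+\mathrm{negl}(n)$.

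Altogether $p^8\le4\sqrt\delta+\mathrm{negl}(n)$, so $p\le2\delta^{1/16}+\mathrm{negl}(n)$. ∎

#### 4.2.4 Two Closing Games

> **Release.** The referee samples $K,t,s\in\{0,1\}^n$ and $(k,E)\leftarrow\mathsf{Encode}(pp,K)$. It derives $pk_0$ and $sk_T$ from $K$. The question consists of
> $$E,\qquad\Delta=k-\sum_{\sigma\in\Omega}k_\sigma,\qquad ct=\mathsf{Enc}_{pk_0}(t),$$
> and an obfuscation $\tilde O$ of $O[sk_T,s]$. The correct answer is $t$.

> **Audit.** The question is a uniform $\ell\in[T]$. The correct answer is $\sum_{\sigma\in\Omega}G_\ell(\sigma)$.

**Lemma 4.10.** *For polynomially bounded $S$ and $T$, Release is $(S,0)$-hard at length $T$.*

*Proof.* Sample the referee's coins at the start, and write $\sigma^*=(k^*,\kappa^*)$. Each of the following changes has negligible effect.

1. Replace the values $\mathsf{PRF}_{\kappa^*}(\ell)$ by independent uniform values $r_\ell$.
2. Put $\Delta_0=k-k^*$. It is uniform and independent of $(pp,K,k,E)$, and $\Delta$ is computable from $\Delta_0$ and the adversary's seeds. By Lemma 4.5(a),
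$$G_\ell(\sigma^*)=\mathsf{Expand}(pp,E,\ell)-\tfrac q2F(K,\ell)-\mathbf A_\ell\Delta_0+(r_\ell-e_\ell).$$
Replace $r_\ell-e_\ell$ by $r_\ell$. The statistical distance is at most $(T+1)w2^{-n}$. Now $k$ is not used outside $\mathsf{Encode}$.
3. Replace $E$ by a uniform string, using Lemma 4.5(b). Now $K$ is used only as a PRF key.
4. Generate the key chain of length $T$ with uniform coins.
5. Replace $\tilde O$ by a simulated program. Fact 2.3 applies because $s$ occurs nowhere else. Now $sk_T$ is unused.
6. For $\ell=T,\dots,1$ in turn, replace $\mathsf{Enc}_{pk_\ell}(sk_{\ell-1})$ by an encryption of zeros. Then do the same for $ct$. At each step the relevant secret key is unused.

In the final experiment the adversary's view is independent of $t$. ∎

**Lemma 4.11.** *Let $S$ and $T$ be polynomially bounded, and put $S'=S+n(\lambda+1)$. Then Audit is $(S,\sqrt{S'/T})$-hard at length $T$.*

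*Proof.* Replace the values $\mathsf{PRF}_{\kappa^*}(\ell)$ by independent uniform $r_\ell$, and condition on $pp$, $k^*$ and $r_0$. Let $\mathsf Q$ consist of the adversary's retained state and its list of seeds. This takes at most $S'$ qubits.

The $r_\ell$ are classical and independent, so their mutual informations with $\mathsf Q$ satisfy
$$\sum_{\ell=1}^T\mathrm I(r_\ell:\mathsf Q)\le\mathrm I(r_1\cdots r_T:\mathsf Q)\le S'.$$
By the quantum Pinsker inequality, the joint state of $r_\ell$ and $\mathsf Q$ is within trace distance $\sqrt{\mathrm I(r_\ell:\mathsf Q)}$ of the product of its marginals. Hence $r_\ell$ can be guessed from $\mathsf Q$ with probability at most $2^{-n}+\sqrt{\mathrm I(r_\ell:\mathsf Q)}$.

A correct answer reveals $r_\ell$, once we subtract $\mathbf A_\ell k^*$ and the contributions of the other seeds. Averaging over $\ell$ and using concavity bounds the winning probability by $2^{-n}+\sqrt{S'/T}$. ∎

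#### 4.2.5 Proof of Theorem 4.4

> **The Lock**
>
> 1. The server sends $j\in[n]$.
> 2. In parallel and with independent coins, run $\mathsf{Del}(2^j,\mathrm{Release})$ and $\mathsf{Del}(2^i,\mathrm{Audit})$ for every $i\in[j]$. The Release instance stops once its question has been sent.
> 3. The client accepts if every audit is accepted and the Release instance reached step 5. Its password and response are the strings $t$ and $s$ of that instance.

There are constantly many rounds, and the client runs in fixed polynomial time.

**Completeness.** With overwhelming probability the honest server passes steps 1–4 of every instance. It passes the audits because it holds the expansions of the kept seeds. In the Release instance it computes, for each $\ell\le T$,
$$\mathsf{Expand}(pp,E,\ell)-\mathbf A_\ell\Delta-\sum_{\sigma\in\Omega}G_\ell(\sigma)=\tfrac q2F(K,\ell)+e_\ell-\sum_{\sigma\in\Omega}\mathsf{PRF}_{\kappa_\sigma}(\ell).$$
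The error in each coordinate is at most $B+n2^nB<q/4$, so rounding recovers the key chain. The question contains $ct$ and $\tilde O$. Finally, $s=0^n$ has probability $2^{-n}$.

**Secrecy.** Fix an efficient server and an inverse polynomial $\varepsilon$. Say that the server *wins* if the client accepts and the server outputs $t$. Let $S$ be a polynomial bound on the combined memory of this server and the lock client. Let $i_0$ be the least positive integer with $2^{i_0}\ge S'/\varepsilon^{32}$. Then $2^{i_0}$ is polynomially bounded.

A win with $j\ge i_0$ requires passing audit $i_0$. Combine the server with the clients of all the other instances. Those clients are efficient whatever their lengths, so the combination is an efficient $S$-qubit server for $\mathsf{Del}(2^{i_0},\mathrm{Audit})$. Lemma 4.11 gives $\delta\le\varepsilon^{16}$. By Theorem 4.8, such wins have probability at most $2\varepsilon+\mathrm{negl}(n)$.

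There are $O(\log n)$ values $j<i_0$. For each $n$, choose the one that contributes the most winning probability. The length $2^j$ is then polynomially bounded. Combine the server with the audit clients, and use its guess of $t$ as the answer in Release. By Lemma 4.10 and Theorem 4.8, the contribution is negligible.

The total winning probability is at most $2\varepsilon+\mathrm{negl}(n)$ for every inverse polynomial $\varepsilon$. Hence it is negligible. ∎

### 4.3 Putting It Together

Theorem 4.4 supplies the lock required by Theorem 4.2. This proves the main result.

**Theorem 4.12.** *Suppose Assumption 1 holds. For every $N\ge2$ and every classical polynomial-time $N$-party function $f$, there is a constant-round protocol without setup that realizes $\mathcal F_f$ against static malicious quantum adversaries corrupting any number of parties. The honest parties are uniform classical polynomial-time machines. The simulator runs in strict quantum polynomial time and has negligible error.*

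For zero-knowledge arguments of knowledge, let $f$ take $(x,w)$ from the prover and give $x$ to the verifier exactly when $w$ is a witness for $x$. For coin flipping with abort, let $f$ give every party the same uniform string.

## A Proof of Lemma 4.5

Let $d_0=\mathrm{poly}(n)$ bound the circuit depth of every output bit of $F(\cdot,\ell)$. Set $B=2^{nd_0}$ and $q=2^{2n}B$. Choose $\nu=\mathrm{poly}(n)$ with $(\nu-1)^\gamma\ge\log q$. Put $m=\nu\log q$, and let $\mathbf G=\mathbf I_\nu\otimes(1,2,\dots,q/2)$.

We use the standard matrix evaluation lemma [GSW13, BGG+14]. Let $\mathbf C\in\mathbb Z_q^{\nu\times Lm}$, and let $f$ be a Boolean circuit of depth $d$ on $L$ bits. One can compute $\mathbf C_f$ from $(\mathbf C,f)$, and an integer matrix $\mathbf R$ from $(\mathbf C,f,x)$, such that
$$(\mathbf C-x\otimes\mathbf G)\,\mathbf R=\mathbf C_f-f(x)\mathbf G.\tag{3}$$
The columns of $\mathbf R$ have $\ell_1$-norm $m^{O(d)}$. The map $\mathbf C\mapsto\mathbf C_f$ has circuit depth $O(d\log m)$.

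This extends to a depth-$d$ function $\varphi$ with values in $\mathbb Z_q^\nu$. Write $\varphi=\sum_i\varphi_i\mathbf Gu_i$, where the $\varphi_i$ are its bits and the $u_i$ are unit vectors. Apply (3) to each $\varphi_i$, multiply by $u_i$, and sum. This gives a vector $a_\varphi$ that does not depend on $x$, and a vector $r$, with
$$(\mathbf C-x\otimes\mathbf G)\,r=a_\varphi-\varphi(x),\qquad\|r\|_1\le m^{O(d)}.\tag{4}$$

**Construction.** Let $L$ be the bit length of a matrix in $\mathbb Z_q^{\nu\times nm}$. Let $pp$ be a uniform $\mathbf C\in\mathbb Z_q^{\nu\times Lm}$.

To encode $K$, choose $k=(\bar k,1)$ with $\bar k$ uniform. Choose $\mathbf X_0\in\mathbb Z_q^{\nu\times nm}$ with uniform first $\nu-1$ rows, and set its last row so that $k^\top\mathbf X_0$ is a fresh LWE error vector. Put $\mathbf X=\mathbf X_0+K\otimes\mathbf G$, and let $x$ be the bits of $\mathbf X$. Output $k$ and $E=(\mathbf X,v)$, where
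$$v^\top=k^\top(\mathbf C-x\otimes\mathbf G)+e^\top$$
and $e$ is another fresh error vector.

**Proof of (a).** Let $f$ be one output bit of $F(\cdot,\ell)$. Let $u$ be the unit vector with $\mathbf Gu=(0,\dots,0,q/2)^\top$, and define $\varphi(x)=\mathbf X_fu$. By (3) applied to $\mathbf X$, the value $k^\top\varphi(x)$ differs from $\frac q2f(K)$ by at most $\nu m^{O(d_0)}$.

Apply (4) to $\mathbf C$ and $\varphi$, which has depth $O(d_0\log m)$. Let $a_\varphi^\top$ be the corresponding row of $\mathbf A_\ell$. Let the corresponding coordinate of $\mathsf{Expand}$ be
$$v^\top r=k^\top a_\varphi-k^\top\varphi(x)+e^\top r .$$
Since $-q/2\equiv q/2\pmod q$, this has the required form. The error is at most
$$\nu m^{O(d_0\log m)}=2^{O(d_0\log^2n)}\le B.$$

**Proof of (b).** The matrix $\mathbf C_0=\mathbf C-x\otimes\mathbf G$ is uniform and independent of $(k,\mathbf X_0)$. Up to signs and known shifts, the last row of $\mathbf X_0$ and the vector $v$ are LWE samples with secret $\bar k$. So $(\mathbf X_0,\mathbf C_0,v)$ is indistinguishable from uniform. For fixed $K$, the triple $(\mathbf X,\mathbf C,v)$ is its image under an efficient bijection. ∎

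## B Proof of Lemma 4.6

Let $q_0=2^{3n}$, and choose $\nu_0=\mathrm{poly}(n)$ with $\nu_0^\gamma\ge3n$. Put $n'=3n\nu_0+2\mu+4n$. Elements of $\mathbb Z_{q_0}^{n'}$ are strings of $L=3nn'$ bits.

Sample $\mathbf M\in\mathbb Z_{q_0}^{m\times n'}$ with a trapdoor, using Fact 2.4. Sample uniform $z\in\{0,1\}^{n'}$ and a uniform integer vector $e_0\in[-2^n,2^n)^m$. The key is $(\mathbf M,u)$ with $u=\mathbf Mz+e_0$. The secret is $z$ together with the trapdoor.

An opening $(b,x)$ of $y$ is valid if $y-\mathbf Mx-bu$ lies in the box $[-2^{2n},2^{2n})^m$. The hash family is $\tau$-wise independent, with $\tau=2(L+\mu+n)$.

**Proof of (a).** Let $x_0$ be the result of trapdoor inversion of $y$, or zero if inversion fails. Let $x_1=x_0-z$. A valid opening satisfies
$$\|y-\mathbf M(x+bz)\|_\infty\le2^{2n}+2^n\le q_0/(8m).$$
Hence $x+bz=x_0$, that is, $x=x_b$.

**Proof of (b).** Prepare the uniform superposition over $b$, $x$ and vectors $e$ in the box. Add $\mathbf Mx+bu$ to the last register and measure it to get $y$.

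The outcome is distributed as if $(b,x,e)$ had been sampled uniformly. For such a sample, the opening with the other bit has noise $e\pm e_0$. This lies in the box except with probability at most $m2^{-n}$. When it does, part (a) shows that the residual state has exactly two terms, with equal amplitudes.

**Proof of (c).** Given a valid opening, the challenger can compute $x_{1-b}=x\pm z$ without the trapdoor. We may therefore make $\mathbf M$ uniform.

By LWE, we may then replace $\mathbf M$ by $\mathbf B\mathbf C+\mathbf F$. Here $\mathbf B\in\mathbb Z_{q_0}^{m\times\nu_0}$ and $\mathbf C\in\mathbb Z_{q_0}^{\nu_0\times n'}$ are uniform, and $\mathbf F$ is an error matrix. Next, replace $u$ by $\mathbf B\mathbf Cz+e_0$, at statistical cost at most $mn'\nu_02^{-n}$. These changes apply in both the real and the uniform game.

The key now depends on $z$ only through $\mathbf Cz$. Except with probability $2^{-n}$, at least
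$$2^{n'-3n\nu_0-n}=2^{2\mu+3n}$$
binary vectors share this value. Condition on $\mathbf B,\mathbf C,\mathbf F,e_0,\mathbf Cz$ and the adversary's first message. Then $x_{1-b}$ is uniform on a set $X$ of at least this size. It is independent of the adversary's state and of $H$.

Fix a string $d$, a bit $v$ and a value $\xi$. The number of $x'\in X$ with $d\cdot x'=v$ and $H(x')=\xi$ is a sum of at most $|X|$ indicators that are $\tau$-wise independent. By [BR94], such a sum deviates from its mean by $A$ or more with probability at most $2(\tau|X|/A^2)^{\tau/2}$. For $A=|X|2^{-\mu-n}$ this is at most $2^{1-\tau}$.

Take a union bound over the $2^{L+1+\mu}$ triples $(d,v,\xi)$. For all but a negligible fraction of $H$, the following then holds for every $d$ at once: the pair $(d\cdot x_{1-b},H(x_{1-b}))$ is $2^{-n}$-close to $d\cdot x_{1-b}$ paired with an independent uniform string.

Under our conditioning, the adversary's choice of $d$ is independent of $x_{1-b}$, and it already knows $d\cdot x_b$. Its views in the two games are therefore statistically close. ∎
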